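\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}
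\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{Killing tensors and symmetries of the Laplacian\\ on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Killing tensor is a polynomial first integral of the geodesic flow.
We show that on a locally symmetric Riemannian manifold every Killing tensor,
of any valence, is the principal symbol of a differential operator commuting with the
Laplacian, and that this operator can be chosen naturally.
We also determine all Killing tensors of all simply connected symmetric spaces. In the
absence of a flat factor they are the logarithmic symmetric tensors on the wonderful
compactification, and we compute their character in every valence.
The result is made explicit for the quaternionic projective spaces and the Cayley plane.
\end{abstract}

\section{Introduction}

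Let $M$ be a connected Riemannian manifold. Let $\Delta=\operatorname{div}\operatorname{grad}$
be its Laplacian and let $\Xi$ be the vector field on $TM$ which generates the geodesic flow.
A symmetric tensor field of valence $d$ is viewed as a function on $TM\simeq T^*M$ which is a
homogeneous polynomial of degree $d$ on each fibre. Tensors and operators have complex
coefficients, and $\sigma_d(Q)$ denotes the principal symbol of a differential operator $Q$
of order at most $d$.

\begin{defi}
A {\bf Killing tensor} is a symmetric tensor field $K$ such that $\Xi K=0$.
Killing tensors form a graded algebra $\K(M)=\bigoplus_d\K^d(M)$.
A {\bf symmetry} of the Laplacian is a differential operator $Q$ such that $[\Delta,Q]=0$.
Symmetries form an algebra $\Sy(M)$, filtered by the order.
\end{defi}

Since $\sigma_{d+1}([\Delta,Q])=2\,\Xi\,\sigma_d(Q)$, taking symbols gives an inclusion
\begin{equation}\label{eq:incl}
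\gr\Sy(M)\subset\K(M).
\end{equation}
The following facts are classical.

\begin{theorem}[\cite{Tho,Del,Tak,Thm}]\label{thm:classical}
A Killing tensor of valence $d$ is determined by its $d$-jet at one point, so that
$\K^d(M)$ is finite dimensional. If $M$ is a simply connected space of constant curvature
and dimension $m$, then $\K(M)$ is generated by the Killing vector fields and
\[
\dim\K^d(M)=\frac1m\binom{m+d}{d+1}\binom{m+d-1}{d}.
\]
\end{theorem}

Killing vector fields commute with $\Delta$. Hence \eqref{eq:incl} is an equality whenever
they generate $\K(M)$. This is the case in constant curvature and on the complex projective
spaces \cite{ST,E}. On a general manifold, Carter \cite{C} found a curvature obstruction to
turning a Killing tensor of valence two into a symmetry. It vanishes for Einstein metrics.

Bolsinov, Matveev, Miranda and Tabachnikov asked in \cite{BMMT} whether Killing vector fields
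generate $\K(M)$ on every symmetric space. Matveev and Nikolayevsky \cite{MN1} showed that
they do not, by exhibiting further Killing tensors of valence two on $\mathbb HP^n$, $n\ge3$,
and on the Cayley plane $\mathbb OP^2$. This leaves two problems for symmetric spaces:
to find all the Killing tensors, and to decide whether they all come from symmetries of the
Laplacian. To our knowledge neither has been solved in arbitrary valence, even in rank one.
We solve both. For the second one we prove the existence of the following structure.

\begin{defi}
A {\bf natural quantization} associates to every locally symmetric Riemannian manifold $M$,
complete or not, a linear map $K\mapsto\widehat K$ from $\K(M)$ to $\Sy(M)$ such that
\begin{enumerate}
\item for $K\in\K^d(M)$, the operator $\widehat K$ has order at most $d$ and
$\sigma_d(\widehat K)=K$;
\item if moreover $K$ is real, then $\widehat K$ is real and its formal adjoint is
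$(-1)^d\widehat K$;
\item the maps $K\mapsto\widehat K$ commute with pullback by local isometries.
\end{enumerate}
\end{defi}

Our tools are the wonderful compactification of De Concini and Procesi \cite{DP} and the work
of Knop on reductive group actions. Knop studied the integral closure of the algebra generated
by the moment map of a cotangent bundle \cite{K1}, and the behaviour at infinity of the
invariant Hamiltonian flows \cite{K2}. In \cite{K3} he proved a vanishing theorem and used it
to lift this integral closure to an algebra of differential operators commuting with the
invariant ones. These constructions are his. What we add is that commuting with the metric
alone, or with the Laplacian alone, singles out exactly these algebras, together with the
treatment of flat factors and of local solutions, and the resulting formulas.

Section \ref{sec:example} gives the Killing tensors of $\mathbb HP^n$ and $\mathbb OP^2$.
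Section \ref{sec:reduction} reduces the general problem to one about regular functions.
It is solved in Section \ref{sec:log} (Theorems \ref{thm:log} and \ref{thm:char}).
A natural quantization is constructed in Section \ref{sec:quant} (Theorem \ref{thm:quant}).

\section{An example in rank one}\label{sec:example}

To the spaces $\mathbb HP^n$, $n\geq 2$, and $\mathbb OP^2$ we attach a complex group
$\widehat G$ and three weights, in Bourbaki's notation:
\[
\begin{array}{c|c|c|c|c}
 & \widehat G & \gamma_1 & \gamma_2 & \omega\\ \hline
\mathbb HP^n & SL_{2n+2}\supset Sp_{2n+2} & \varepsilon_1-\varepsilon_{2n+2}
 & \varepsilon_2-\varepsilon_{2n+1} & \varepsilon_1+\varepsilon_2\\
\mathbb OP^2 & E_6\supset F_4 & \varpi_2 & \varpi_1+\varpi_6-\varpi_2 & \varpi_1
\end{array}
\]
Let $V(\lambda)$ be the irreducible $\widehat G$-module of highest weight $\lambda$.

\begin{theorem}\label{thm:rankone}
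For these spaces and every $d\ge0$ one has, in the representation ring of $Sp_{2n+2}$,
respectively of $F_4$,
\begin{equation}\label{eq:rankone}
\K^d=\sum_{\substack{a\ge b\ge0\\ a+b\le d}}V(a\gamma_1+b\gamma_2)
-\sum_{\substack{a\ge b\ge0\\ a+b\le d-1}}V(a\gamma_1+b\gamma_2+\omega).
\end{equation}
\end{theorem}

\begin{proof}
We use Theorems \ref{thm:knop} and \ref{thm:log} below. They identify $\K^d$ with the
equivariant Euler characteristic of $S^d\T$, where $\T$ is the logarithmic tangent bundle of
the wonderful compactification $\Xb$.

Here $\Xb$ is the Grassmannian of planes in $\C^{2n+2}$, respectively the complex Cayley plane
$E_6/P_1$, and the boundary $D$ is a smooth hyperplane section \cite{A}.
The exact sequence $0\to\T\to T_{\Xb}\to\Oo_D(1)\to0$ gives
$[\T]=[T_{\Xb}]+1-[\Oo(1)]$ in equivariant $K$-theory. Hence
\[
\sum_d[S^d\T]\,t^d=\frac{1-t\,[\Oo(1)]}{1-t}\sum_j[S^jT_{\Xb}]\,t^j .
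\]
The variety $\Xb$ is a Hermitian symmetric space of rank two, homogeneous under $\widehat G$,
and $\Oo(1)$ has weight $\omega$. By Schmid's theorem \cite{S}, $S^jT_{\Xb}$ is the direct sum
of the irreducible homogeneous bundles of highest weights $a\gamma_1+b\gamma_2$ with
$a\ge b\ge0$ and $a+b=j$. These weights are dominant, so the Borel--Weil--Bott theorem gives
\eqref{eq:rankone}.
\end{proof}

\begin{rem}
For the Cayley plane, formula \eqref{eq:rankone} gives
\begin{align*}
\dim\K^1&=1+78-27=52,\\
\dim\K^2&=52+2430+650-1728=1404,\\
\dim\K^3&=1404+43758+34749-46332-7722=25857.
\end{align*}
For $\mathbb HP^3$ it gives $\dim\K^1=36$ and $\dim\K^2=708$. The differences
$\dim\K^2-\dim S^2\K^1$ are $26$ and $42$. These are the dimensions of the spaces of tensors
found in \cite{MN1}.
\end{rem}

\section{Reduction to the semisimple case -- Killing tensors as regular functions}
\label{sec:reduction}

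\begin{lemma}\label{lem:extend}
A Killing tensor on a connected open subset of a simply connected symmetric space extends
uniquely to the whole space.
\end{lemma}

\begin{proof}
Consider the sheaf of Killing tensors of valence $d$. By Theorem \ref{thm:classical} its stalks
are finite dimensional, and sections over a connected open set inject into each stalk.
By homogeneity all stalks have the same dimension. The sheaf is therefore locally constant,
hence constant.
\end{proof}

A simply connected symmetric space is a product $E\times N$, where $E$ is Euclidean and the
transvection group of $N$ is semisimple. Let $G_\R$ be the universal cover of this group.
Let $\g=\h\oplus\p$ be its complexified Lie algebra, decomposed under the involution $\theta$
attached to a base point. The metric on $\p$ is the restriction of a nondegenerate invariant
form on $\g$, which is a multiple of the Killing form for each irreducible factor of $N$.
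We use it to identify $\g$ with $\g^*$. The Laplacian of $N$ is the corresponding Casimir
operator.

Let $G$ be the complex adjoint group of $\g$, and put
\[
H=G^\theta,\qquad X=G/H,\qquad TX\simeq T^*X=G\times_H\p .
\]
Let $\fa\subset\p$ be a Cartan subspace, $r$ its dimension, $A=\exp\fa$ the corresponding torus
and $L$ the centralizer of $\fa$ in $G$. The set $\fa_\reg$ consists of the elements of $\fa$
at which no restricted root vanishes. A choice of positive restricted roots gives opposite
parabolic subgroups $P=LU$ and $LU^-$. We write $\fu$, $\fu^-$ for the Lie algebras of $U$, $U^-$.
Then $\dim X=r+\dim\fu$. The restricted Weyl group $W=N_H(\fa)/(H\cap L)$ is a reflection group
on $\fa$. Thus $I=\C[\fa]^W$ is a polynomial algebra, with generators of degrees
$d_1,\dots,d_r$, and $\C[\fa]$ is a free $I$-module of rank $|W|$.

\begin{theorem}[Kostant--Rallis \cite{KR}]\label{thm:KR}
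\leavevmode
\begin{enumerate}
\item One has $H=H^0\,(H\cap A)$, where $H^0$ is the identity component.
\item The set $\Ad(H^0)\fa_\reg$ is open and dense in $\p$, and isomorphic to
$H\times_{N_H(\fa)}\fa_\reg$. Restriction to $\fa$ identifies $\C[\p]^H$ with $I$.
\item All fibres of the resulting map $\p\to\fa/W$ have dimension $\dim\p-r$, and this map is
a submersion on a dense subset of each fibre.
\end{enumerate}
\end{theorem}

The general fibre contains no critical point. By the third statement, the critical set of
$\p\to\fa/W$ therefore has codimension at least two.

Let $\widetilde G$ be the simply connected cover of $G$, let $\widetilde H$ be the preimage of
$H$, and put $\widetilde A=\exp\fa\subset\widetilde G$ and
$\widetilde X=\widetilde G/\widetilde H^0$. The natural maps $N\to\widetilde X$ and $N\to X$
are locally analytic embeddings of $N$ as a totally real submanifold of maximal dimension.
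Regular tensors and regular differential operators thus restrict injectively to $N$.

The algebra $\C[T\widetilde X]$ consists of the regular functions $f$ on
$\widetilde G\times\p$ such that $f(gh,\xi)=f(g,\Ad(h)\xi)$ for $h\in\widetilde H^0$.
The geodesic flow is $(g,\xi)\mapsto(g\exp t\xi,\xi)$.
A symmetric tensor field $K$ on $N$ which lies in a finite dimensional $G_\R$-module belongs to
$\C[T\widetilde X]$. Indeed, this module is a rational $\widetilde G$-module, and
$K(g,\xi)=(g^{-1}K)(1,\xi)$. In particular $\K(N)\subset\C[T\widetilde X]$.

\begin{lemma}\label{lem:torus}
Let $f\in\C[T\widetilde X]$ satisfy $\Xi^jf=0$ for some $j\ge1$. Then $\Xi f=0$,
\begin{equation}\label{eq:Ainv}
f(ga,\xi)=f(g,\xi)\qquad\text{for all } g\in\widetilde G,\ a\in\widetilde A,\ \xi\in\fa,
\end{equation}
and $f$ descends to a regular function on $TX$.
\end{lemma}

\begin{proof}
Let $\xi\in\fa$. A regular function on the torus $\widetilde A$ is a finite linear combination
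of characters. So $t\mapsto f(g\exp t\xi,\xi)$ is a finite linear combination of exponentials.
It is also a polynomial, hence it is constant. Thus $\Xi f$ vanishes on
$\widetilde G\times\fa$, and everywhere by Theorem \ref{thm:KR}(2).
For $\xi$ outside a countable union of hyperplanes, $\exp(\C\xi)$ is Zariski dense in
$\widetilde A$. This proves \eqref{eq:Ainv} for such $\xi$, and by continuity for all $\xi$.

Let $\mathfrak t\supset\fa$ be a $\theta$-stable Cartan subalgebra. The centre of $\widetilde G$
lies in the maximal torus $\exp(\mathfrak t\cap\h)\widetilde A$. With Theorem \ref{thm:KR}(1)
this gives $\widetilde H=\widetilde H^0(\widetilde H\cap\widetilde A)$.
For $a\in\widetilde H\cap\widetilde A$, the function $f(ga,\Ad(a)^{-1}\xi)$ belongs to
$\C[T\widetilde X]$. It agrees with $f$ on $\widetilde G\times\fa$ by \eqref{eq:Ainv}, hence
everywhere. So $f$ is invariant under $\widetilde H$.
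\end{proof}

The argument for the product formula below is the one used in \cite{MN2} when one factor is
compact, with Lemma \ref{lem:torus} in the place of compactness.

\begin{prop}\label{prop:product}
One has $\K(N)=\{f\in\C[TX]\mid\Xi f=0\}$ and $\K(E\times N)=\K(E)\otimes\K(N)$.
\end{prop}

\begin{proof}
The first equality follows from Lemma \ref{lem:torus}.

Let $K\in\K^d(E\times N)$. This space is a finite dimensional $G_\R$-module. So the functions
$K(v,\cdot)$ on $TN$, for $v\in TE$, lie in finitely many isotypic components and have degree
at most $d$. By Frobenius reciprocity they span a finite dimensional subspace of
$\C[T\widetilde X]$. Thus $K$ is a finite sum of products of a symmetric tensor field on $E$
and an element of $\C[T\widetilde X]$.

Write $K=\sum_jK_j$, where $K_j$ has degree $j$ along the fibres of $TE$. We have
$\Xi=\Xi_E+\Xi_N$. These two vector fields commute, $\Xi_E$ raises $j$ by one and $\Xi_N$
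preserves it. The equation $\Xi K=0$ gives $\Xi_NK_0=0$ and $\Xi_NK_j=-\Xi_EK_{j-1}$.
By induction $\Xi_N^{j+1}K_j=0$. Lemma \ref{lem:torus} then gives $\Xi_NK=0$, and so
$\Xi_EK=0$. Hence $K\in\K(E)\otimes\K(N)$. The other inclusion is clear.
\end{proof}

Since $\K(E)$ is given by Theorem \ref{thm:classical}, it remains to describe $\K(N)$.

\section{Logarithmic description of the space of Killing tensors}\label{sec:log}

In this section we show that the Killing tensors of $N$ are the tensors on $X$ with
logarithmic behaviour at infinity. We then compute their character by restricting them to the
closed orbit of the compactification. The base point of $X$ is denoted by $o$.

\begin{theorem}[De Concini--Procesi \cite{DP}]\label{thm:DP}
There is a smooth projective $G$-variety $\Xb$, containing $X$ as a dense open orbit, with the
following properties.
\begin{enumerate}
\item The boundary $D=\Xb\setminus X$ is a union of $r$ smooth irreducible divisors
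$D_1,\dots,D_r$ with normal crossings. Their intersection $Y$ is the only closed orbit.
\item There is an $A$-stable locally closed subvariety $\Sigma\simeq\C^r$, on which $A$ acts
diagonally by linearly independent characters, with $A\cdot o=(\C^*)^r$. Its origin $y$ lies in
$Y$ and has stabilizer $P$. The action map $U^-\times\Sigma\to\Xb$ is an open embedding, under
which the $D_i$ correspond to the coordinate hyperplanes of $\Sigma$.
\end{enumerate}
\end{theorem}

Let $\T=T_{\Xb}(-\log D)$ be the locally free sheaf of vector fields tangent to all the $D_i$.
Let $Z$ be the total space of the dual bundle. It is a smooth variety containing $TX$ as an
open subset, and
\[
\C[Z]=\bigoplus_dH^0(\Xb,S^d\T).
\]

\begin{theorem}[Knop {\cite[\S4]{K3}}; see also \cite{BB}]\label{thm:knop}
One has $H^i(\Xb,S^d\T)=0$ for all $i>0$ and $d\ge0$.
\end{theorem}

By Theorem \ref{thm:DP}(2), the vector fields coming from $\fu^-\oplus\fa$ generate $\T$ at $y$.
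The set where $\g$ generates $\T$ is open, is $G$-stable and contains the only closed orbit.
So it is all of $\Xb$. Dually, $Z$ is a subbundle of $\Xb\times\g$, and the projection
\[
\mu:Z\longrightarrow\g
\]
is proper. On $TX$ it is given by $\mu(g,\xi)=\Ad(g)\xi$, and its components are the Killing
vector fields. By properness, $\C[Z]$ is a finite module over the algebra $\mu^*\C[\g]$ which
they generate.

\begin{theorem}\label{thm:log}
One has $\K(N)=\C[Z]$, that is, $\K^d(N)=H^0(\Xb,S^d\T)$ for all $d$.
In particular $\K(N)$ is a normal, finitely generated algebra, and a finite module over the
algebra generated by the Killing vector fields.
\end{theorem}

\begin{proof}
The derivation $\Xi$ of the domain $\C[TX]$ vanishes on $\mu^*\C[\g]$. It therefore vanishes on
every element which is algebraic over $\mu^*\C[\g]$. Hence $\C[Z]\subset\K(N)$.

For the converse, observe that the fibre of $Z$ at $a\cdot o$, for $a\in A$, is $\Ad(a)\p$, which
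contains $\fa$. By continuity the fibre $Z_x$ contains $\fa$ for every $x\in\Sigma$. We obtain a
morphism
\[
\Phi:G\times\Sigma\times\fa\longrightarrow Z,\qquad \Phi(g,x,\xi)=(gx,\Ad(g)\xi).
\]
Let $\xi\in\fa_\reg$. On the subspace $(\fu\oplus\fu^-)\oplus T_y\Sigma\oplus\fa$, the
differential of $\Phi$ at $(1,y,\xi)$ is
\[
(\eta,v,\zeta)\longmapsto(\eta\cdot y+v,\ [\eta,\xi]+\zeta).
\]
It is injective, because $\ad\xi$ is invertible on $\fu\oplus\fu^-$. This subspace has
dimension $2\dim\fu+2r=\dim Z$. So $\Phi$ is a submersion at $(1,y,\xi)$.

Let $K\in\K(N)$. By Proposition \ref{prop:product} it is a rational function on $Z$, regular
on $TX$. By \eqref{eq:Ainv}, for $x=a\cdot o$ we have
\begin{equation}\label{eq:pullback}
K(\Phi(g,x,\xi))=K(ga,\xi)=K(g,\xi).
\end{equation}
The last expression is regular on all of $G\times\Sigma\times\fa$. Since $\Phi$ is a submersion
at $(1,y,\xi)$, the function $K$ is bounded near the point $(y,\xi)$ of $Z$. This point lies on
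each of the irreducible divisors $Z|_{D_i}$, whose union is $Z\setminus TX$. So $K$ has a pole
along none of them, and $K\in\C[Z]$.
\end{proof}

Write $\K=\K(N)$, and let $Z_Y$ be the restriction of $Z$ to $Y=G/P$. The fibre $Z_y$ is
$P$-stable and contains $\fa$. For $\xi\in\fa_\reg$, the group $U$ acts simply transitively on
$\xi+\fu$. Comparing dimensions we get $Z_y=\fa\oplus\fu$, so that
\[
Z_Y=G\times_P(\fa\oplus\fu).
\]
As $P$ acts trivially on $(\fa\oplus\fu)/\fu$, there is a $G$-invariant projection
$q:Z_Y\to\fa$. We identify $I$ with the algebra of $G$-invariant elements of $\K$.
By \eqref{eq:pullback}, an element $f\in I$ restricts to $f\circ q$ on $Z_Y$.

\begin{lemma}\label{lem:restriction}
Restriction to $Z_Y$ and pullback by $q$ define an isomorphism of graded $G$-algebras
\[
\psi:\K\otimes_I\C[\fa]\longrightarrow\C[Z_Y].
\]
\end{lemma}

\begin{proof}
We first compare the fields of fractions. The map $(gL,\xi)\mapsto\Phi(g,y,\xi)$ is an open
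embedding of $G/L\times\fa_\reg$ in $Z_Y$. So the function field of $Z_Y$ is
$F=\C(G/L\times\fa)$. By \eqref{eq:pullback}, restriction embeds $\K$ in $F$, sending $K$ to
$(gL,\xi)\mapsto K(g,\xi)$. The group $W$ acts on $F$ through
$n\cdot(gL,\xi)=(gn^{-1}L,\Ad(n)\xi)$, and $\K\subset F^W$.

Conversely, let $f\in F^W$. It defines a rational function on $G\times_{N_H(\fa)}\fa_\reg$,
which is a dense open subset of $Z$ by Theorem \ref{thm:KR}(2). The map
$(gL,\xi)\mapsto\Ad(g)\xi$ is an immersion for $\xi\in\fa_\reg$, so $f$ is algebraic over
$\mu^*\C[\g]$. After multiplication by a nonzero element of $\mu^*\C[\g]$ it becomes integral
over this algebra, hence regular on the smooth variety $Z$. Thus $F^W$ is the field of fractions
of $\K$.

Since $W$ acts faithfully on $\fa$, Galois theory shows that a basis of $\C[\fa]$ over $I$ is a
basis of $F$ over $F^W$. Hence $\psi$ is injective and its image has field of fractions $F$.
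Moreover $\C[Z_Y]$ is finite over $\K$, since $\mu$ is proper on $Z_Y$.

Next we show that $\Spec\K\to\fa/W$ is smooth outside a closed set of codimension at least two.
The critical set of the composite $Z\to\fa/W$ contains no divisor. On $TX$ this follows from
Theorem \ref{thm:KR}. For the divisors $Z|_{D_i}$ it holds because the point $(y,\xi)$,
$\xi\in\fa_\reg$, is not critical, by \eqref{eq:pullback}.

Now let $C$ be a prime divisor of $\Spec\K$. As $\K$ is normal, $\Spec\K$ is smooth at the
general point of $C$. The map $Z\to\Spec\K$ is proper and dominant, hence surjective, so some
prime divisor of $Z$ dominates $C$. At the general point of this divisor $Z\to\fa/W$ is a
submersion. Therefore $\Spec\K\to\fa/W$ is a submersion at the general point of $C$.

Let $\Omega\subset\Spec\K$ be the open set where this map is smooth. Then
$\Omega\times_{\fa/W}\fa$ is smooth over $\fa$, hence normal. The finite birational extension
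$\psi$ is therefore an isomorphism over $\Omega$. So every element of $\C[Z_Y]$ is a section over
$\Omega$ of the free $\K$-module $\K\otimes_I\C[\fa]$. Since $\K$ is normal and the complement
of $\Omega$ has codimension at least two, this section extends to $\Spec\K$. Thus $\psi$ is onto.
\end{proof}

Let $R(\fu)$ be the set of roots in $\fu$ of a maximal torus of $L$, and let $W_G$ and $W_L$ be
the Weyl groups of $G$ and $L$.

\begin{theorem}\label{thm:char}
As a graded $G$-module, $\K(N)$ is isomorphic to $I\otimes\bigoplus_jH^0(Y,S^jT_Y)$.
Its character is
\begin{equation}\label{eq:char}
\sum_{d\ge0}\ch\K^d(N)\,t^d=\prod_{i=1}^r\frac1{1-t^{d_i}}\
\sum_{w\in W_G/W_L}\ \prod_{\beta\in R(\fu)}\frac1{(1-te^{-w\beta})(1-e^{w\beta})}.
\end{equation}
\end{theorem}

\begin{proof}
The sequence $0\to\fu\to\fa\oplus\fu\to\fa\to0$ shows that $\T|_Y$ is an extension of $T_Y$ by a
trivial bundle of rank $r$. One has $H^i(Y,S^jT_Y)=0$ for $i>0$. This is the
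Grauert--Riemenschneider theorem for the moment map of $T^*Y$, which is proper and generically
finite, the canonical bundle of $T^*Y$ being trivial (see \cite{Br}). Hence the graded
character of $\C[Z_Y]$ is
\[
(1-t)^{-r}\sum_j\ch H^0(Y,S^jT_Y)\,t^j .
\]
By Lemma \ref{lem:restriction} it is also the graded character of $\K$ multiplied by
$(1-t)^{-r}\prod_i(1-t^{d_i})$. This proves the first assertion.

The fixed points of the maximal torus in $Y$ are indexed by $W_G/W_L$, and the tangent weights at
the point $w$ are the $-w\beta$, $\beta\in R(\fu)$. The Atiyah--Bott fixed point formula for
the bundles $S^jT_Y$ now gives \eqref{eq:char}.
\end{proof}

\begin{rem}
When $P$ is a Borel subgroup, $\bigoplus_jH^0(Y,S^jT_Y)$ is the algebra of functions on the
nilpotent cone of $\g$. If $e_1,e_2,\dots$ are the degrees of the basic invariants of $\g$,
Kostant's description of that cone \cite{Ko} gives
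\[
\sum_d\dim\K^d(N)\,t^d=\frac{\prod_j(1-t^{e_j})}{(1-t)^{\dim\g}\prod_i(1-t^{d_i})}.
\]
For $\C P^2$ this is $(1-t^3)/(1-t)^8=1+8t+36t^2+119t^3+\cdots$, in agreement with \cite{E}.
\end{rem}

\section{Construction of a natural quantization}\label{sec:quant}

Let $\D$ be the sheaf of differential operators on $\Xb$ generated by $\Oo_{\Xb}$ and $\T$.
Its filtration by the order satisfies $\D^{\le d}/\D^{\le d-1}=S^d\T$. The algebra
$\U=H^0(\Xb,\D)$ contains the vector fields of $\g$, hence the Casimir operator $\Delta$.
It is Knop's algebra of completely regular operators. We recall the two properties that we need,
with their proofs.

\begin{lemma}[\cite{K3}]\label{lem:U}
One has $\gr\U=\C[Z]$. An element of $\U$ which commutes with $\g$ is central in $\U$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:knop} and induction on $d$, we have $H^1(\Xb,\D^{\le d-1})=0$. So every
section of $S^d\T$ is the symbol of a section of $\D^{\le d}$.

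Let $Q\in\U$ commute with $\g$, and suppose that $\ad Q\neq0$ on $\U$. There is then a smallest
integer $e$, possibly negative, such that $[Q,\U^{\le d}]\subset\U^{\le d+e}$ for all $d$.
The map $\ad Q$ induces a nonzero derivation of degree $e$ of $\gr\U=\C[Z]$, which vanishes on
$\mu^*\C[\g]$. This is impossible, because $\C[Z]$ is a domain of characteristic zero which is
algebraic over $\mu^*\C[\g]$.
\end{proof}

\begin{prop}\label{prop:commutant}
One has $\Sy(N)=\U$ and $\gr\Sy(N)=\K(N)$. Every symmetry of the Laplacian of $N$ commutes with
all $G_\R$-invariant differential operators.
\end{prop}

\begin{proof}
Lemma \ref{lem:U}, applied to $\Delta$, gives $\U\subset\Sy(N)$. With \eqref{eq:incl} and
Theorem \ref{thm:log} we get
\[
\C[Z]=\gr\U\subset\gr\Sy(N)\subset\K(N)=\C[Z].
\]
All these spaces are equal, and $\Sy(N)=\U$ follows by induction on the order.
An invariant differential operator commutes with $\g$, hence with $\Delta$. It therefore lies in
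$\U$, where it is central by Lemma \ref{lem:U}.
\end{proof}

\begin{theorem}\label{thm:quant}
There exists a natural quantization. In particular, on every locally symmetric Riemannian
manifold, every Killing tensor is the principal symbol of a differential operator commuting with
the Laplacian.
\end{theorem}

\begin{proof}
We first treat a simply connected symmetric space $E\times N$.

The group $\Isom(N)$ has finitely many components and a semisimple identity component, so its
finite dimensional representations are completely reducible. By Proposition
\ref{prop:commutant}, $\sigma_d$ maps the finite dimensional space of real symmetries of order at
most $d$ onto the real Killing tensors of valence $d$. Choose an $\Isom(N)$-equivariant section
$\Op_N$ of this map. Formal adjoints of symmetries are symmetries, so we may replace $\Op_N(K)$ by
$\frac12\big(\Op_N(K)+(-1)^d\Op_N(K)^*\big)$. We then extend $\Op_N$ by complex linearity.

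On $E$ we use the Weyl ordering. Take orthonormal coordinates $x$ and fibre coordinates $\xi$.
Let $\Op_0$ send $f(x)\xi^\alpha$ to $f(x)\partial^\alpha$, and put
\[
\Op_E=\Op_0\circ\exp\big(\tfrac12\,\partial_x\cdot\partial_\xi\big).
\]
This map is $\Isom(E)$-equivariant, and it sends real tensors of valence $d$ to real operators
$Q$ with $Q^*=(-1)^dQ$. The identities
\[
[\Delta,\Op_0(f)]=\Op_0\big((2\Xi+\Delta_x)f\big),\qquad
(2\Xi+\Delta_x)\circ e^{\frac12\partial_x\cdot\partial_\xi}
=e^{\frac12\partial_x\cdot\partial_\xi}\circ2\Xi
\]
give $[\Delta,\Op_E(K)]=2\Op_E(\Xi K)$. So $\Op_E$ sends Killing tensors to symmetries.

By Proposition \ref{prop:product}, the map $\Op=\Op_E\otimes\Op_N$ is defined on all of
$\K(E\times N)$. It takes values in $\Sy(E\times N)$ and has the first two properties of a
natural quantization. It is equivariant under $\Isom(E\times N)=\Isom(E)\times\Isom(N)$.
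We fix one such map for each isometry class of simply connected symmetric spaces.

Let now $M$ be locally symmetric and locally isometric to $E\times N$, and let $K\in\K(M)$.
Cover $M$ by connected open sets $V$ with isometric open embeddings $\varphi:V\to E\times N$.
By Lemma \ref{lem:extend}, $\varphi_*K$ extends uniquely to a Killing tensor $K_\varphi$ on
$E\times N$. Put
\[
\widehat K|_V=\varphi^*\Op(K_\varphi).
\]
Near any point, two such embeddings differ by an isometry of $E\times N$. By equivariance, the
local operators agree on overlaps and do not depend on the embeddings. They define a symmetry
$\widehat K$ on $M$, and the map $K\mapsto\widehat K$ commutes with pullback by local isometries.
\end{proof}

\end{document}
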